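\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\geqslant}
\newcommand{\les}{\leqslant}
\newcommand{\lesa}{\lesssim}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}

\begin{document}

\title[Long range scattering for large critical data]{Long Range Scattering for the Cubic Dirac Equation on $\RR^{1+1}$ with Large Data in a Critical Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a solution of the massive Thirring model, with data of any size in the unweighted critical space $B^{1/2}_{1,1}$, obeys the pointwise bounds of a linear wave if and only if the data has no eigenvalues or resonances. In that case we find its pointwise asymptotics, uniformly up to and beyond the light cone.
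\end{abstract}
\maketitle

\section{Introduction}

We study the large time behaviour of the cubic Dirac equation, or massive Thirring model \cite{Thirring},
\begin{equation}\label{eqn - thirring}\begin{split}
(\p_t+\p_x)u&=iv+i|v|^2u\\
(\p_t-\p_x)v&=iu+i|u|^2v
\end{split}\end{equation}
for $u,v:\RR^{1+1}\to\CC$, with data $(u,v)(0)=\Psi=(f,g)$.

Candy \cite{Candy} proved that (\ref{eqn - thirring}) is globally well-posed in $H^s$ for every $s\g0$. Pointwise asymptotics were obtained by Candy and Lindblad \cite{CL}. They showed that if $\langle x\rangle^{7/2}\Psi$ is small in $H^5$, then inside the light cone $u$ and $v$ decay like $(t-x)^{-1/2}$ and $(t+x)^{-1/2}$, and differ from a linear wave by a logarithmic phase. Later work uses the integrability of the model \cite{KM,PS}. Saalmann \cite{Saalmann} treated generic data in $H^2\cap H^{1,1}$ away from the light cone, and He, Liu and Qu \cite{HLQ} treated generic data with $\langle x\rangle\Psi\in H^2$ in all regions. Both papers allow finitely many solitons. All of these results on asymptotics require a weight and at least two derivatives.

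Our aim is to remove the weight, to lower the regularity to the scaling threshold, and to replace smallness by a condition which is necessary as well as sufficient. We work in the Besov space $B^{1/2}_{1,1}\subset L^1\cap L^2$, with norm
$$\|\Psi\|_{B^{1/2}_{1,1}}=\|\Psi\|_{L^1}+\int_0^\infty\|\Psi(\cdot+h)-\Psi\|_{L^1}\frac{dh}{h^{3/2}}.$$
The second term is invariant under the scaling of the massless equation. The first is invariant under the scaling of the non-relativistic limit, the cubic Schr\"odinger equation.

To state the condition, let $\Omega=\{\lambda\neq0\,|\,0\les\arg\lambda\les\frac\pi2\}$ and $k=\frac12(\lambda^2-\lambda^{-2})$. For $\lambda\in\Omega$ consider
\begin{equation}\label{eqn - spectral}
\p_x\phi=L\phi,\qquad L=\frac i2k\sigma+\frac i4\big(|f|^2-|g|^2\big)\sigma-\frac{i\lambda}2Q(g)+\frac i{2\lambda}Q(f),
\end{equation}
where $\sigma=\mathrm{diag}(1,-1)$ and $Q(g)=\left(\begin{smallmatrix}0&\bar g\\ g&0\end{smallmatrix}\right)$. Let $\phi$ be the solution with $e^{-ixk/2}\phi\to(1,0)^T$ as $x\to+\infty$, and put
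$$a_\xi(\lambda)=e^{-i\xi k/2}\phi_1(\xi),\qquad a(\lambda)=\lim_{\xi\to-\infty}a_\xi(\lambda).$$
The zeros of $a$ in the interior of $\Omega$ are the \emph{eigenvalues} of the data, and those on the boundary are its \emph{resonances}. Inside the light cone we write $t=\rho\cosh y$, $x=\rho\sinh y$, and define $\lambda_+=ie^{-y/2}$, $\lambda_-=e^{-y/2}$ and
\begin{equation}\label{eqn - phase}
\Theta_\pm(t,x)=\mp\frac2\pi\int_{\rho^{-1/2}\les|s|\les1}\ln\big|a_{x+t\tanh(s-y)}\big(\lambda_\pm e^{s/2}\big)\big|\,\frac{ds}s.
\end{equation}
If $a$ has no zeros, this integral converges for bounded $y$ and large $\rho$, which is the only range that matters. Where it diverges we set $\Theta_\pm=0$. Finally, for a positive measure $\mu$ on $\RR$, let
$$\mc I\mu(x)=\int_\RR\frac{d\mu(\xi)}{|x-\xi|^{1/2}}.$$

\begin{theorem}\label{thm - main}
Let $\Psi\in B^{1/2}_{1,1}$. The following are equivalent.
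\begin{enumerate}
\item[(i)] The function $a$ has no zeros in $\Omega$.
\item[(ii)] There is a finite measure $\mu$ such that, for every $t\g0$ and almost every $x$,
$$|u(t,x)|\les\mc I\mu(x-t),\qquad|v(t,x)|\les\mc I\mu(x+t).$$
\end{enumerate}
Both hold, with $\mu(\RR)\lesa\|\Psi\|_{B^{1/2}_{1,1}}$, if this norm is below an absolute constant.

Whenever they hold, there are $f_\pm\in C([-1,1])$, vanishing at the endpoints, with $|f_\pm(\frac xt)|^2=\pm\frac1\pi\ln|a(\lambda_\pm)|$, and a finite measure $\mu$, such that
\begin{equation}\label{eqn - asymptotics}\begin{split}
u(t,x)&=\frac1{\sqrt{t-x}}\Big(e^{i\rho+i\Theta_+}f_+\big(\tfrac xt\big)+e^{-i\rho+i\Theta_-}f_-\big(\tfrac xt\big)\Big)+o(1)\,\mc I\mu(x-t),\\
v(t,x)&=\frac1{\sqrt{t+x}}\Big(e^{i\rho+i\Theta_+}f_+\big(\tfrac xt\big)-e^{-i\rho+i\Theta_-}f_-\big(\tfrac xt\big)\Big)+o(1)\,\mc I\mu(x+t).
\end{split}\end{equation}
Here the main terms are taken to be zero for $|x|\g t$, and $o(1)\to0$ in $L^\infty_x(\RR)$ as $t\to\infty$. We have $\Theta_\pm=|f_\pm|^2\ln\rho+o(\ln\rho)$ locally uniformly in $y$. If $\ln(2+|x|)\Psi\in L^1$, then after changing the arguments of $f_\pm$, (\ref{eqn - asymptotics}) holds with $\Theta_\pm=|f_\pm(\frac xt)|^2\ln\rho$.
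\end{theorem}

When $\mu$ is a point mass at the origin, (ii) is the interior decay found in \cite{CL}. In general it is a superposition of translates of that bound, and it allows for the fact that critical data may be unbounded. With one more derivative we reach the space $B^{3/2}_{1,1}=\{\Psi\,|\,\Psi,\p_x\Psi\in B^{1/2}_{1,1}\}$ of the dispersive estimate for the linear Dirac equation, and the bounds become uniform.

\begin{theorem}\label{thm - uniform}
Let $\Psi\in B^{3/2}_{1,1}$. Then $\sup_{t>0}t^{1/2}\|(u,v)(t)\|_{L^\infty}<\infty$ if and only if $a$ has no zeros in $\Omega$. In that case the remainders in (\ref{eqn - asymptotics}) are $o(t^{-1/2})$ uniformly in $x\in\RR$. If $\Psi$ is small in $B^{3/2}_{1,1}$, then
$$\|(u,v)(t)\|_{L^\infty}\lesa t^{-1/2}\|\Psi\|_{B^{3/2}_{1,1}}.$$
\end{theorem}

No larger Besov space can replace $B^{1/2}_{1,1}$ in the small data statement of Theorem \ref{thm - main}, see Remark \ref{rem - sharp}. The classes of data in \cite{CL,Saalmann,HLQ} all lie in $B^{1/2}_{1,1}$ and satisfy the logarithmic moment condition, and those of \cite{CL,HLQ} lie in $B^{3/2}_{1,1}$. Under their stronger hypotheses these papers give a power rate for the remainder, which we do not. Nor do we describe the solution when (i) fails. The coefficient of $\ln\rho$ above agrees with \cite{Saalmann}.\footnote{The arXiv version of \cite{CL} has $2|f_\pm|^2$, because the identity $UV=\frac14((U+V)^2-(U-V)^2)$ is used there with $\frac12$ in place of $\frac14$.} Two results on the cubic Schr\"odinger equation are closely related. Chen \cite{Chen} proved asymptotics in $L^2$, with a generalised phase, for the defocusing equation, and showed that the purely logarithmic phase can fail for smooth integrable data. Kamvissis \cite{Kamvissis} found a logarithmic loss of decay caused by resonances in the focusing equation.\\

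The proof builds on the steepest descent method of Deift and Zhou \cite{DZ93}, in the $\db$ form due to McLaughlin, Miller and Dieng \cite{MM,DMM}. The usual argument switches between two triangular factorisations of the jump matrix at the stationary point. This treats all of the radiation as if it came from the origin, which is why a weight is needed. We use a factorisation for every point $\xi$ of the initial line, and at each frequency choose the point from which a wave of that frequency reaches $(t,x)$. The error is then an integral in $\xi$ of localised errors. It is not small enough for a Neumann series, and we control it instead by an energy estimate, which is a quantitative form of Zhou's vanishing lemma \cite{Zhou}. The converse implication follows by transporting an approximate eigenfunction along rays.

\section{The Lax Pair}

We write $\lambda=e^{w/2}$ with $w=s+i\alpha$, so that $\Omega=\{0\les\alpha\les\pi\}$ and $k=\sinh w$. Set
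$$\theta=x\sinh w+t\cosh w.$$
For $n\in\ZZ$ let $\Omega_n=\Omega\cap\{|s-n|\les1\}$, and always write $N=e^{|n|}$. Let $\Sigma=(\RR\cup i\RR)\setminus\{0\}$. For real $\lambda$ we put $\kappa=1$ and $F^\dagger=F^*$, the conjugate transpose. For imaginary $\lambda$ we put $\kappa=-1$ and $F^\dagger=\sigma F^*\sigma$. We assume throughout that $\Psi\neq0$.

The matrix $L$ is traceless, and $L^\dagger=-L$ on $\Sigma$. Let $\psi$ solve (\ref{eqn - spectral}) with $e^{ixk/2}\psi\to(0,1)^T$ as $x\to-\infty$. We have $\Im k\g0$ on $\Omega$ and $L-\frac i2k\sigma\in L^1_x$. Hence Volterra iteration shows that $e^{-ixk/2}\phi$ and $e^{ixk/2}\psi$, as elements of $L^\infty_x$, are continuous in $(\lambda,\Psi)\in\Omega\times(L^1\cap L^2)$ and analytic in the interior of $\Omega$. Moreover $a=\det(\phi,\psi)$. On $\Sigma$ we have $|\phi_1|^2+\kappa|\phi_2|^2=1$, so $|a|\g1$ on the imaginary axis.

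If $a\neq0$, the matrix $\Phi=(\phi,\psi/a)$ has determinant one, and on $\Sigma$ the product $\Phi^\dagger\Phi$ is independent of $x$. Computing its diagonal entries at $x=\pm\infty$ gives
\begin{equation}\label{eqn - J0}
J_0:=\Phi^\dagger\Phi=\begin{pmatrix}1&r\\ \kappa\bar r&|a|^{-2}\end{pmatrix},\qquad|a|^{-2}=1+\kappa|r|^2,
\end{equation}
which defines the reflection coefficient $r$.

The off-diagonal part of $L$ is large as $\lambda\to0,\infty$. We remove it by a frequency localised variant of the transformations of Pelinovsky and Saalmann \cite{PS}.

\begin{lemma}[Gauge Transformation]\label{lem - gauge}
Let $m\in\{0,1\}$ and $\Psi\in B^{1/2+m}_{1,1}$. There are functions $\mu_n\g0$ with
\begin{equation}\label{eqn - mu sum}
\sum_nN^m\|\mu_n\|_{L^1}\lesa\|\Psi\|_{B^{1/2+m}_{1,1}},
\end{equation}
and uniformly bounded maps $T_n:\Omega_n\times\RR\to SL_2(\CC)$, analytic in $\lambda$, with the following properties.
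\begin{enumerate}
\item[(a)] $T_n^\dagger T_n=I$ on $\Sigma$, and $\sup_{\Omega_n}|T_n-I|$ has $L^1_x$ norm $O(1)$ and vanishes as $|x|\to\infty$.
\item[(b)] $\p_xT_nT_n^{-1}+T_nLT_n^{-1}=(\frac i2k+D_n)\sigma+R_n$, where $R_n$ is off-diagonal, $|R_n|\lesa\mu_n$, and $\|\sup_{\Omega_n}|D_n|\|_{L^1}\lesa1$.
\item[(c)] On $\Omega_n\cap\Omega_{n+1}$ we have $|T_n-T_{n+1}|(x)\lesa\int_{|\xi-x|\les1/N}(\mu_n+\mu_{n+1})\,d\xi$.
\end{enumerate}
The constants depend only on an upper bound for the norm of $\Psi$, and $\Psi\mapsto(N^m\mu_n)_n$ is continuous into $\ell^1L^1$.
\end{lemma}

\begin{proof}
Let $\Psi_n=(f_n,g_n)$ be a mollification of $\Psi$ at scale $1/N$. Then
\begin{equation}\label{eqn - besov}
\sum_n\Big(N^{1/2}\|\Psi-\Psi_n\|_{L^1}+N^{-1/2}\|\p_x\Psi_n\|_{L^1}\Big)\lesa\|\Psi\|_{B^{1/2}_{1,1}},\qquad\|\Psi_n\|_{L^\infty}\les\|\p_x\Psi_n\|_{L^1}.
\end{equation}
The substitution $(\lambda,f,g,x)\mapsto(\lambda^{-1},g,f,-x)$ preserves (\ref{eqn - spectral}), and the computations below do not depend on $\arg\lambda$. So we only construct $T_n$ for $n\g0$, where $|\lambda|^2\approx N$. Let $Y(g)=Q(g)\sigma$. Then
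\begin{equation}\label{eqn - commutators}
[Y(g),\sigma]=2Q(g),\qquad[Y(g),Q(g)]=-2|g|^2\sigma.
\end{equation}
For odd $j$ the matrix $\lambda^jY(g)$ is traceless, and on $\Sigma$ it changes sign under $\dagger$. Thus (a) will be clear from the definitions.

If $m=0$, take $T_n=\exp(\lambda^{-1}Y(g_n))$. The exponent is bounded by (\ref{eqn - besov}), and (\ref{eqn - commutators}) gives
$$T_n\Big(\frac i4\lambda^2\sigma-\frac i2\lambda Q(g_n)\Big)T_n^{-1}=\frac i4\lambda^2\sigma+\frac i2|g_n|^2\sigma+O\big(N^{-1/2}|g_n|^3\big).$$
Hence the matrix in (b) equals $\frac i2k\sigma+\frac i4(|f|^2-|g|^2+2|g_n|^2)\sigma+O(\mu_n)$, where
$$\mu_n=N^{1/2}|\Psi-\Psi_n|+N^{-1/2}\Big(|\p_x\Psi_n|+|\Psi|+|\Psi_n|\big(|\Psi|^2+|\Psi_n|^2\big)\Big).$$

If $m=1$, then $\Psi$ is bounded, and we first transform by $\exp(\lambda^{-1}Y(g))$. Expanding one order further, the resulting matrix is
\begin{equation}\label{eqn - first step}
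\frac i2k\sigma+\frac i4|\Psi|^2\sigma-\frac i{2\lambda}Q(q)+O\big(|\lambda|^{-2}(|\Psi|+|\p_x\Psi|)\big),\qquad q=2i\p_xg-f-|f|^2g-\tfrac13|g|^2g.
\end{equation}
Its off-diagonal entries are odd in $\lambda$, so for them the error has the factor $|\lambda|^{-3}$. As $W^{1,1}$ is an algebra contained in $B^{1/2}_{1,1}$, we have $q\in B^{1/2}_{1,1}$. Let $q_n$ be its mollification, and take
$$T_n=\exp(\lambda^{-3}Y(q_n))\exp(\lambda^{-1}Y(g)).$$
The commutator of $\lambda^{-3}Y(q_n)$ with $\frac i4\lambda^2\sigma$ replaces $q$ by $q-q_n$ in (\ref{eqn - first step}). Since $|q_n|\lesa N^{1/2}$, the other new terms are $O(N^{-3/2}(|\p_xq_n|+|q_n|+|\Psi|+|\p_x\Psi|))$. So (b) holds with
$$\mu_n=N^{-1/2}|q-q_n|+N^{-3/2}\big(|\p_xq_n|+|\Psi|+|\p_x\Psi|\big).$$

In both cases (\ref{eqn - mu sum}) and the continuity follow from (\ref{eqn - besov}). For (c), apply the inequality
$$|F(x)|\lesa\int_{|\xi-x|\les1/N}\big(N|F|+|F'|\big)\,d\xi$$
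to $\Psi_n-\Psi_{n+1}$ or $q_n-q_{n+1}$. When $n=-1$, apply it instead to each exponent in $T_{-1}$ and $T_0$.
\end{proof}

We fix $m$, and choose data $\Psi^j\in C_0^\infty$ converging to $\Psi$ in $B^{1/2+m}_{1,1}$ so quickly that $\mu_n+\sum_j|\mu_n^j-\mu_n|$ still satisfies (\ref{eqn - mu sum}). From now on $\mu_n$ denotes this common majorant. Implicit constants may depend on $\Psi$, but unless stated otherwise they are the same for all the $\Psi^j$. For small data they are absolute.

The next lemma gives a factorisation of $J_0$ for each point $\xi\in\RR$. Let
$$\Pi(A,B)=\begin{pmatrix}1&0\\A&1\end{pmatrix}\begin{pmatrix}1&B\\0&1\end{pmatrix},\qquad\mc J(\ell,A,B)=\Pi(A,B)^\dagger e^{2\ell\sigma}\Pi(A,B).$$

\begin{lemma}[Factorisation]\label{lem - factor}
Assume that $a$ has no zeros in $\Omega$. Then $|a|\approx1$ on $\Omega$. After adding the indicator function of a bounded interval to finitely many $\mu_n$, there are continuous functions $A_n,B_n$ on $\Omega_n\times\RR$, analytic in $\lambda$, and real functions $\ell_n$ on $(\Omega_n\cap\Sigma)\times\RR$, such that
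\begin{equation}\label{eqn - variation}
|e^{-i\xi k}\p_\xi A_n|+|e^{i\xi k}\p_\xi B_n|\lesa\mu_n(\xi),\qquad|\p_\xi\ell_n|\lesa\mu_n(\xi).
\end{equation}
On $\Sigma$ the triple $F_n=(\ell_n,A_n,B_n)$ satisfies
\begin{equation}\label{eqn - limits}
F_n(+\infty)=(0,0,r),\qquad F_n(-\infty)=(\ln|a|,\kappa|a|^2\bar r,0),
\end{equation}
and, wherever the left hand sides are defined,
\begin{equation}\label{eqn - gluing}
|\mc J(F_n(\xi))-J_0|\lesa\int_{\xi-1/N}^{\xi+1/N}\mu_n,\qquad|F_n(\xi)-F_{n+1}(\xi)|\lesa\int_{\xi-1/N}^{\xi+1/N}(\mu_n+\mu_{n+1}).
\end{equation}
The same holds for $\Psi^j$ with $j$ large, and the corresponding functions converge locally uniformly to those of $\Psi$. If $\Psi$ is small, then $a$ has no zeros and the $\mu_n$ need no modification.
\end{lemma}

\begin{proof}
Let $\tilde\phi=T_n\phi$ and $\tilde\psi=T_n\psi$. By Lemma \ref{lem - gauge} and Volterra iteration, $e^{-i\xi k/2}\tilde\phi$ and $e^{i\xi k/2}\tilde\psi$ are bounded uniformly in $n$, and
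$$e^{-i\xi k/2}\tilde\phi_1(\xi)=\exp\Big(-\int_\xi^\infty D_n\Big)+O(\|\mu_n\|_{L^1}).$$
So $|e^{-i\xi k/2}\tilde\phi_1|\approx1$ for all $\xi$, except for finitely many $n$. For small data there are no exceptions. Letting $\xi\to-\infty$ gives $|a|\approx1$ on these $\Omega_n$, and on the others this holds by hypothesis. For exceptional $n$, the function $e^{-i\xi k/2}\tilde\phi_1$ tends to $1$ and $a$ as $\xi\to+\infty$ and $\xi\to-\infty$, uniformly on $\Omega_n$. It is therefore bounded below for $|\xi|\g\xi_0$, for some $\xi_0\g1$.

Wherever this lower bound has been obtained, define
$$\ell_n=\ln|\tilde\phi_1|,\qquad A_n=\tilde\phi_1\tilde\phi_2,\qquad B_n=\frac{\tilde\psi_1}{a\tilde\phi_1}.$$
Then $T_n\Phi=\mathrm{diag}(\tilde\phi_1,\tilde\phi_1^{-1})\Pi(A_n,B_n)$, so $\mc J(F_n)=J_0$ on $\Sigma$. The diagonal entries in Lemma \ref{lem - gauge}(b) are imaginary on $\Sigma$, and we compute
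$$\p_\xi A_n=(R_n)_{12}\tilde\phi_2^2+(R_n)_{21}\tilde\phi_1^2,\qquad\p_\xi B_n=\frac{(R_n)_{12}}{\tilde\phi_1^2},\qquad\p_\xi\ell_n=\Re\frac{(R_n)_{12}\tilde\phi_2}{\tilde\phi_1}.$$
This gives (\ref{eqn - variation}). The normalisations of $\phi$ and $\psi$ give $\ell_n(\pm\infty)$ and $A_n(+\infty)=B_n(-\infty)=0$. The other two limits in (\ref{eqn - limits}) are read off from $\mc J(F_n)=J_0$. The second bound in (\ref{eqn - gluing}) follows from Lemma \ref{lem - gauge}(c).

For exceptional $n$ and $|\xi|<\xi_0$, define $F_n$ by linear interpolation in $\xi$, and add the indicator function of $[-\xi_0,\xi_0]$ to $\mu_n$. In this range the left hand sides of (\ref{eqn - variation}) and (\ref{eqn - gluing}) are bounded above and the right hand sides are bounded below. Finally, the claims about $\Psi^j$ follow from the continuity of $T_n$, $\phi$ and $\psi$ with respect to the data.
\end{proof}

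Until Section \ref{sec - converse} we assume that $a$ has no zeros, and we discard the finitely many $\Psi^j$ not covered by the lemma. By (\ref{eqn - variation}) and (\ref{eqn - limits}),
\begin{equation}\label{eqn - r bound}
|r|+|F_n|\lesa\|\mu_n\|_{L^1}\qquad\text{on }\Omega_n\cap\Sigma.
\end{equation}

We now bring in the time variable. A direct computation shows that (\ref{eqn - thirring}) is the compatibility condition of the Lax pair \cite{KM}
\begin{equation}\label{eqn - lax}\begin{split}
(\p_t+\p_x)\Phi&=\Big(\tfrac i2(\lambda^2-|v|^2)\sigma-i\lambda Q(v)\Big)\Phi,\\
(\p_t-\p_x)\Phi&=\Big(\tfrac i2(\lambda^{-2}-|u|^2)\sigma-i\lambda^{-1}Q(u)\Big)\Phi.
\end{split}\end{equation}
Half the difference of these equations is (\ref{eqn - spectral}) with $(u,v)$ in place of $(f,g)$. Suppose the data is one of the $\Psi^j$. Then the solution is smooth and compactly supported at each time, and $\Phi$ extends to a solution of (\ref{eqn - lax}). To the right of the support $\phi=e^{i\theta/2}(1,0)^T$, and to the left $\psi=e^{-i\theta/2}(0,1)^T$. Define
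$$M=\Phi e^{-i\theta\sigma/2},\qquad J=M^\dagger M=e^{i\theta\sigma/2}J_0e^{-i\theta\sigma/2},\qquad\gamma=\frac14\int_x^\infty\big(|u|^2+|v|^2\big)(t,\xi)\,d\xi,$$
with $J$ defined on $\Sigma$. Repeat the case $m=1$ of the proof of Lemma \ref{lem - gauge} at time $t$, with $q$ in place of $q_n$. The transformed matrix is $\frac i2k\sigma+\frac i4(|u|^2+|v|^2)\sigma$ up to an error $O(|\lambda|^{-2})$ in $L^1_x$. Together with the analogous computation at $\lambda=0$, this gives
\begin{equation}\label{eqn - expansion}
M=\begin{cases}\big(I-\lambda^{-1}Q(v)\sigma\big)e^{-i\gamma\sigma}+O(|\lambda|^{-2})&\text{as }\lambda\to\infty,\\[2pt]
\big(I-\lambda Q(u)\sigma\big)e^{i\gamma\sigma}+O(|\lambda|^2)&\text{as }\lambda\to0,\end{cases}
\end{equation}
uniformly in $x$ and $\arg\lambda$. In particular, at $t=0$ the matrix $T_nM$ is within $O(1/N)$ of a diagonal unitary matrix. Hence
\begin{equation}\label{eqn - smooth tail}
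|r|+|F_n|=O(1/N)\qquad\text{on }\Omega_n\cap\Sigma.
\end{equation}
The constants in (\ref{eqn - expansion}) and (\ref{eqn - smooth tail}) are not uniform in $j$ or $t$, and we only use these bounds qualitatively.

\section{An Energy Estimate}

Fix $(t,x)$ and one of the data $\Psi^j$. We extend $SL_2(\CC)$ valued functions from the interior of $\Omega$ to the other three quadrants by the rules
\begin{equation}\label{eqn - symmetry}
F(-\lambda)=\sigma F(\lambda)\sigma,\qquad F(\bar\lambda)=(F(\lambda)^*)^{-1}.
\end{equation}
Let $F_+$ be the boundary value on $\Sigma$ from the first and third quadrants, and $F_-$ the boundary value from the other two. Then $F_-=(F_+^\dagger)^{-1}$. In particular $M_+=M_-J$, where $J(-\lambda)=\sigma J(\lambda)\sigma$. We will often use that inversion on $SL_2(\CC)$ is the restriction of a linear isometry, the adjugate.

Let $P$ be an $SL_2(\CC)$ valued function satisfying (\ref{eqn - symmetry}), which is $C^1$ off $\Sigma$ and has non-tangential boundary values almost everywhere. Assume that $P$ is analytic near $0$ and $\infty$, with $P(0)$ and $P(\infty)$ diagonal and unitary, and that the pointwise derivative $\db P$ is bounded. We measure the failure of $P$ to have the analyticity and the jump of $M$ by
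$$d\mm=|\db P|\,dA+|P_+^\dagger P_+-J|\,|d\lambda|,$$
where $dA$ is area measure and $|d\lambda|$ is length measure on $\Sigma$. Let $E=PM^{-1}$. By (\ref{eqn - expansion}), $E$ is bounded and has diagonal unitary limits $E_0$ and $E_\infty$ at $0$ and $\infty$. Let $\nn$ be the distributional derivative $\db E$.

\begin{lemma}[Energy Estimate]\label{lem - energy}
Suppose that $\|P\|_{L^\infty}+\|\db P\|_{L^2(\CC)}\lesa1$ and $\mm(\CC)<\infty$. Then
\begin{equation}\label{eqn - energy}
\|E-E_\infty\|_{L^4(\CC)}^2+\|E_\pm-E_\infty\|^2_{L^2(\Sigma)}\lesa\mm(\CC),
\end{equation}
and $\nn$ is a measure which satisfies, for every Borel set $S$,
\begin{equation}\label{eqn - n bound}
|\nn|(S)\lesa\mm(S)^{1/2}\mm(\CC)^{1/2}.
\end{equation}
The same holds with $E_0$, $|\lambda|^{-2}\mm$, $|\lambda|^{-2}\nn$ in place of $E_\infty$, $\mm$, $\nn$, if the norms in (\ref{eqn - energy}) are taken in the variable $1/\lambda$.
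\end{lemma}

\begin{proof}
We only use that $J^\dagger=J$, $\det J=1$, $|J|\lesa1$, and that the diagonal entries of $J$ are $\gtrsim1$. The matrix $J^{-1}$ has the same properties, and $\|\db P\|_{L^2}$ is conformally invariant. So the last statement follows from the others by the change of variable $\lambda\mapsto1/\lambda$.

Let $\mc C=\frac1{\pi\lambda}*\db P$. The Calder\'on--Zygmund, Sobolev and trace inequalities give
\begin{equation}\label{eqn - cauchy}
\|\mc C\|_{L^4(\CC)}+\|\mc C\|_{L^2(\Sigma)}\lesa\|\db P\|_{L^{4/3}}\les\|\db P\|_{L^1}^{1/2}\|\db P\|_{L^2}^{1/2}\lesa\mm(\CC)^{1/2}.
\end{equation}
The function $H=E_\infty M-P+\mc C$ is bounded and analytic in each quadrant. It is $O(1/|\lambda|)$ at infinity, and $H(-\lambda)=\sigma H(\lambda)\sigma$. Moreover
$$H_+-H_-J=\mc C(I-J)-(P_+-P_-J)=:e,\qquad\|e\|_{L^2(\Sigma)}\lesa\mm(\CC)^{1/2}.$$
Let $h=(h_1,h_2)$ be a row of $H$, so that $h_l(-\lambda)=\epsilon_lh_l(\lambda)$ with $\epsilon_1=-\epsilon_2=\pm1$. Put
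$$U_l=\int_{\RR_+}h_{l,+}\overline{h_{l,-}}\,|d\lambda|,\qquad V_l=\int_{i\RR_+}h_{l,+}\overline{h_{l,-}}\,|d\lambda|,\qquad\mc E=\|e\|_{L^2(\Sigma)}\|h_-\|_{L^2(\Sigma)}.$$
Cauchy's theorem for $h_l(\lambda)\overline{h_l(\bar\lambda)}$ in the first quadrant gives $U_l=i\epsilon_lV_l$. Summing over $l$ and using the jump relation,
$$\int_{\RR_+}h_-Jh_-^*\,|d\lambda|=i\epsilon_1\int_{i\RR_+}h_-J\sigma h_-^*\,|d\lambda|+O(\mc E).$$
On $\RR_+$ the matrix $J$ is uniformly positive definite, and on $i\RR_+$ the matrix $J\sigma$ is Hermitian. Taking real parts, we get $\|h_-\|^2_{L^2(\RR_+)}\lesa\mc E$, and hence $|V_l|=|U_l|\lesa\mc E$. On $i\RR_+$ the Hermitian part of $J$ is its diagonal. Therefore
$$\|h_-\|^2_{L^2(i\RR_+)}\lesa|V_1+V_2|+\mc E\lesa\mc E.$$
We conclude that $\|H_\pm\|_{L^2(\Sigma)}\lesa\|e\|_{L^2(\Sigma)}$. As $H$ is the Cauchy integral of its jump, the dual of the trace bound in (\ref{eqn - cauchy}) gives $\|H\|_{L^4(\CC)}\lesa\|e\|_{L^2(\Sigma)}$. Since
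$$|E-E_\infty|=|MP^{-1}-E_\infty^{-1}|\lesa|H|+|\mc C|,$$
we obtain (\ref{eqn - energy}).

Off $\Sigma$ we have $\db E=(\db P)P^{-1}E$, and on $\Sigma$ we have $E_+-E_-=(P_+-P_-J)P_+^{-1}E_+$. Hence $d|\nn|\lesa(1+|E-E_\infty|)\,d\mm$, with $E=E_+$ on $\Sigma$. Both $\|\db P\|_{L^{4/3}(S)}$ and $\|P_+^\dagger P_+-J\|_{L^2(S\cap\Sigma)}$ are $\lesa\mm(S)^{1/2}$. So (\ref{eqn - n bound}) follows from H\"older's inequality and (\ref{eqn - energy}).
\end{proof}

\section{Pointwise Bounds}

Let $t\g0$. A linear wave with phase $\theta$ has group velocity $-\tanh s$, so it reaches $(t,x)$ from the point
$$X(s)=x+t\tanh s.$$
This is reflected in the identity
\begin{equation}\label{eqn - decay of exp}
|e^{i(\theta-\xi k)}|=\exp\big(-(X(s)-\xi)\cosh s\,\sin\alpha\big).
\end{equation}
Define
$$\tau_n=1+\frac tN,\qquad p_n(s,\xi)=\frac{N(X(s)-\xi)}{\sqrt{\tau_n}},\qquad G_n(t,x,\xi)=\Big(\sqrt{\tau_n}+N\min_{|s-n|\les1}|X(s)-\xi|\Big)^{-1},$$
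and
$$\Gamma^\pm(t,x)=\sum_ne^{\pm n/2}\int_\RR G_n(t,x,\xi)\mu_n(\xi)\,d\xi.$$
The kernels satisfy
\begin{equation}\label{eqn - kernel}
e^{\pm n/2}G_n\lesa\min\big\{|x\pm t-\xi|^{-1/2},\,Nt^{-1/2}\big\},\qquad\|e^{\pm n/2}G_n\|_{L^2_x}\lesa1.
\end{equation}
Indeed $x\pm t-\xi=X(s)-\xi\pm te^{\mp s}/\cosh s$, so $e^{\pm n}|x\pm t-\xi|\lesa N|X(s)-\xi|+\tau_n$ whenever $|s-n|\les1$. Minimising in $s$ bounds this by $G_n^{-2}$. The bound by $Nt^{-1/2}$ follows from $\tau_n\g t/N$. The $L^2_x$ bound holds because $\{t\tanh s\,|\,|s-n|\les1\}$ is an interval of length $\lesa\tau_n/N$.

\begin{theorem}\label{thm - bounds}
If $a$ has no zeros in $\Omega$, then $|u|\lesa\Gamma^-$ and $|v|\lesa\Gamma^+$ for every $t\g0$ and almost every $x$.
\end{theorem}

\begin{proof}
By continuous dependence in $L^2$ \cite{Candy}, it suffices to treat the data $\Psi^j$. Fix $(t,x)$. Choose $0\les\chi\in C_0^\infty(-1,1)$ with $\sum_n\chi(s-n)=1$, and a smooth non-decreasing $\eta$ with $\eta=0$ on $(-\infty,0]$ and $\eta=1$ on $[1,\infty)$. Let $\chi_n=\chi(s-n)\eta(2-\sqrt{\tau_n}\sin\alpha)$. For a large integer $n_1\g t$, define on $\Omega$
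$$A=-\sum_{|n|\les n_1}\chi_n\int_\RR\eta(-p_n)e^{-i\theta}\p_\xi A_n\,d\xi,\qquad B=\sum_{|n|\les n_1}\chi_n\int_\RR\eta(p_n)e^{i\theta}\p_\xi B_n\,d\xi.$$
On $\Omega\cap\Sigma$ let $\ell=\sum_{|n|\les n_1}\chi(s-n)\ell_n(\lambda,X(s))$, and put
\begin{equation}\label{eqn - parametrix}
\delta(\lambda)=\exp\Big(\frac1{\pi i}\int_\RR\frac{\ell(\sqrt z)}{z-\lambda^2}\,dz\Big),\qquad P=\delta^\sigma\,\Pi(A,B),
\end{equation}
where $\sqrt z\in\Omega$ and $\delta^\sigma=\mathrm{diag}(\delta,\delta^{-1})$. We extend $P$ by (\ref{eqn - symmetry}). As $\ln|\delta|$ is the Poisson integral of $\ell$, we have $|\delta|\approx1$, and $|\delta|=e^\ell$ on $\Omega\cap\Sigma$. By (\ref{eqn - variation}) and (\ref{eqn - decay of exp}), $A$ and $B$ are bounded, so $|P|\lesa1$. Near $0$ and $\infty$ we have $P=\delta^\sigma$, which is analytic in $\lambda^2$, with $\delta(\infty)=1$ and $|\delta(0)|=1$.

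We first estimate $\db P$. The derivative only falls on the cutoffs. For $|s-n|\les1$ we have $|\p_sp_n|\approx t/(N\sqrt{\tau_n})\les\sqrt{\tau_n}$. On the support of $\eta(\pm p_n)$ we have $|e^{\pm i(\theta-\xi k)}|\les e^{-c|p_n|\sqrt{\tau_n}\sin\alpha}$. A derivative of $\eta(\pm p_n)$ forces $|p_n|\les1$, and a derivative of the cutoff in $\alpha$ forces $\sqrt{\tau_n}\sin\alpha\g1$. Consequently
\begin{equation}\label{eqn - dbar P}
|\p_{\bar w}P|\lesa\sum_{|n|\les n_1}\int_\RR K_n\mu_n\,d\xi,\qquad K_n=\Big(\sqrt{\tau_n}e^{-c|p_n|}+e^{-c|p_n|\sqrt{\tau_n}\sin\alpha}\Big)1_{\{|s-n|\les1,\ \sqrt{\tau_n}\sin\alpha\les2\}}.
\end{equation}
Integrating in $\alpha$ gives
\begin{equation}\label{eqn - K integrals}
\int_0^\pi K_n\,d\alpha\lesa e^{-c|p_n|}+\frac{\tau_n^{-1/2}}{1+|p_n|},\qquad\int_0^\pi K_n^2\,d\alpha\lesa\sqrt{\tau_n}e^{-c|p_n|}+1.
\end{equation}
We also have
\begin{equation}\label{eqn - s integral}
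\int_{|s-n|\les1}e^{-c|p_n|/2}\,ds\lesa\tau_n^{-1/2},
\end{equation}
by a change of variables if $t\g N$, and trivially if $t<N$. Hence $\|K_n\|_{L^1(ds\,d\alpha)}\lesa G_n$ and $\|K_n\|_{L^2(ds\,d\alpha)}\lesa1$. In particular $\|\db P\|_{L^2(\CC)}\lesa\sum_n\|\mu_n\|_{L^1}\lesa1$.

Next we estimate the jump. On $\Sigma$ we have $\chi_n=\chi(s-n)$. By (\ref{eqn - variation}) and (\ref{eqn - limits}),
$$\int_\RR\eta(p_n)\p_\xi B_n\,d\xi=B_n(X(s))+O\Big(\int_{|p_n|\les1}\mu_n\,d\xi\Big),$$
and similarly for $A_n$. Thus, up to such errors, $(\ell,e^{i\theta}A,e^{-i\theta}B)$ is the convex combination $\sum_n\chi(s-n)F_n(X(s))$ when $|s|\les n_1$. Since $P^\dagger P=\mc J(\ell,A,B)$ and $\mc J$ is Lipschitz on bounded sets, (\ref{eqn - gluing}) gives
\begin{equation}\label{eqn - jump error}
|P^\dagger P-J|\lesa\sum_{|n-s|\les1}\int_\RR e^{-c|p_n|}\mu_n\,d\xi\qquad\text{for }|s|\les n_1.
\end{equation}
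For $|s|>n_1$ the left hand side is $O(e^{-|s|})$ by (\ref{eqn - smooth tail}), because the integrals defining $A$ and $B$ are averages of $e^{-i\theta}A_n$ and $e^{i\theta}B_n$. We take $n_1$ so large, depending on $j$ and $(t,x)$, that this range contributes at most $\min\{\Gamma^+,\Gamma^-,(1+t)^{-1}\}$ to $\int(1+|\lambda|^{-2})|P^\dagger P-J|\,|d\lambda|$. On $\Omega_n$ we have $|\db P|\,dA\approx e^{n/2}|\p_{\bar w}P|\,ds\,d\alpha$ and $|d\lambda|\approx e^{n/2}ds$. Therefore (\ref{eqn - dbar P})--(\ref{eqn - jump error}) and Lemma \ref{lem - energy} give
\begin{equation}\label{eqn - masses}
\int d\mm+\int d|\nn|\lesa\Gamma^+,\qquad\int|\lambda|^{-2}d\mm+\int|\lambda|^{-2}d|\nn|\lesa\Gamma^-.
\end{equation}

It remains to recover $u$ and $v$. By (\ref{eqn - expansion}) we have $E_\infty=e^{i\gamma\sigma}$, $E_0=\delta(0)^\sigma e^{-i\gamma\sigma}$, and
$$E=E_\infty\big(I+\lambda^{-1}Q(v)\sigma\big)+O(|\lambda|^{-2})\ \text{ at }\infty,\qquad E=E_0\big(I+\lambda Q(u)\sigma\big)+O(|\lambda|^2)\ \text{ at }0.$$
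On the other hand $E=E_\infty+\frac1{\pi\lambda}*\nn$ by Liouville's theorem, and near $0$ and $\infty$ the measure $\nn$ is carried by $\Sigma$. Comparing the two expressions along the ray $\arg\lambda=\frac\pi4$, we obtain by dominated convergence
\begin{equation}\label{eqn - reconstruction}
Q(v)\sigma=\frac{E_\infty^{-1}}\pi\int d\nn,\qquad Q(u)\sigma=-\frac{E_0^{-1}}\pi\int\frac{d\nn}{\lambda^2},\qquad E_0-E_\infty=-\frac1\pi\int\frac{d\nn}\lambda.
\end{equation}
The theorem now follows from (\ref{eqn - masses}).
\end{proof}

By (\ref{eqn - kernel}), the case $m=0$ shows that (i) implies (ii), with $d\mu=C\sum_n\mu_n\,d\xi$. The case $m=1$ gives $|u|+|v|\lesa t^{-1/2}\sum_nN\|\mu_n\|_{L^1}$. In view of (\ref{eqn - mu sum}) and Lemma \ref{lem - factor}, this proves the decay estimates in Theorems \ref{thm - main} and \ref{thm - uniform}, including the statements for small data.

\section{Interior Region}

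For $|x|<t$ we have $\theta=\rho\cosh(w+y)$, whose stationary points in $\Omega$ are $\lambda_\pm$. Note that $\kappa=\mp1$ at $\lambda_\pm$. Near these points we compare $M$ with the classical parabolic cylinder model of Its \cite{Its}, which we recall in our notation.

Let $\kappa\in\{1,-1\}$ and $r_*\in\CC$ with $1+\kappa|r_*|^2>0$, and let $\nu=\frac\kappa{2\pi}\ln(1+\kappa|r_*|^2)$. For $\Im\zeta>0$ put
\begin{equation}\label{eqn - model parametrix}
P_*(\zeta)=(\kappa\zeta)^{i\nu\sigma}\,\Pi\Big(\frac{\kappa\bar r_*e^{-i\kappa\zeta^2/2}}{1+\kappa|r_*|^2}\,\omega_-(\zeta),\ r_*e^{i\kappa\zeta^2/2}\,\omega_+(\zeta)\Big),
\end{equation}
where the power is the principal branch and $\omega_\pm$ is the indicator function of $\{|\arg(\pm\kappa\zeta)|<\frac\pi4\}$. Extend $P_*$ by $P_*(\bar\zeta)=(P_*(\zeta)^\dagger)^{-1}$. Then there is a bounded analytic $Z:\CC\setminus\RR\to SL_2(\CC)$, whose boundary values from above and below satisfy
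$$Z_+=Z_-J_*,\qquad J_*=\begin{pmatrix}1&r_*e^{i\kappa\zeta^2/2}\\ \kappa\bar r_*e^{-i\kappa\zeta^2/2}&1+\kappa|r_*|^2\end{pmatrix},$$
and such that, as $\zeta\to\infty$,
\begin{equation}\label{eqn - model}
ZP_*^{-1}=I+\frac{Z_1}\zeta+O(|\zeta|^{-2}),\qquad(Z_1)_{21}=\bar r_*\beta_\kappa(|r_*|),\qquad|(Z_1)_{21}|^2=\nu.
\end{equation}
Here $Z_1$ is off-diagonal, and $\beta_\kappa$ is a continuous function, explicit in terms of the Gamma function. See \cite{DZ03,DMM} for $\kappa=-1$ and \cite{BJM} for $\kappa=1$. The forms used there reduce to ours by exchanging the two components and by the map $Z(\zeta)\mapsto\overline{Z(-\bar\zeta)}$.

Choose weights $W_n(\xi)\g1$ which tend to infinity as $|n|+|\xi|\to\infty$, so slowly that $\sum_nN^m\|W_n\mu_n\|_{L^1}<\infty$. Define $\widetilde\Gamma^\pm$ as $\Gamma^\pm$, with $W_n\mu_n$ in place of $\mu_n$. Let $u^{as}$ and $v^{as}$ denote the main terms in (\ref{eqn - asymptotics}).

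\begin{lemma}\label{lem - interior}
There are continuous functions $f_\pm$ on $(-1,1)$, with $|f_\pm(\tanh y)|^2=\pm\frac1\pi\ln|a(\lambda_\pm)|$, for which the following holds. Let $(u_j,v_j)$ be the solutions corresponding to a subsequence of the $\Psi^j$, and define $u^{as}_j,v^{as}_j$ using $f_\pm$ and the phases (\ref{eqn - phase}) of their data. Suppose that $t_j\to\infty$ and that $x_j/t_j$ converges in $(-1,1)$. If $\widetilde\Gamma^+(t_j,x_j)\lesa t_j^{-1/2}$, then
$$t_j^{1/2}(v_j-v_j^{as})(t_j,x_j)\to0.$$
The same holds for $u_j$ if $\widetilde\Gamma^-(t_j,x_j)\lesa t_j^{-1/2}$.
\end{lemma}

\begin{proof}
We give the proof for $v$, and indicate the changes for $u$ at the end. We omit the index $j$ and pass to subsequences freely. Near $\lambda_\pm$ we use the variable $\zeta$ defined by
$$\lambda=\lambda_\pm\exp\Big(\frac{\kappa\zeta}{2\sqrt\rho}\Big),\qquad\kappa=\mp1.$$
Locally $\Omega$ corresponds to $\Im\zeta\g0$. Also $s+y=\kappa\Re\zeta/\sqrt\rho$, and $\theta=\kappa(\rho+\frac12\zeta^2)+o(1)$ locally uniformly. We may assume that $r(\lambda_\pm)e^{i\kappa\rho}\to r_*$, so that $J\to J_*$ locally uniformly. By (\ref{eqn - J0}), $\nu$ is the limit of $\pm\frac1\pi\ln|a(\lambda_\pm)|$.

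\emph{Step 1: the limit of $P$.} By (\ref{eqn - r bound}), $\ell$ is bounded and is dominated by a fixed integrable function of $s$. By (\ref{eqn - variation}) and (\ref{eqn - limits}),
\begin{equation}\label{eqn - ell limit}
\big|\ell-1_{\{s+y<0\}}\ln|a|\big|\lesa\sum_n\int_{|\xi|\g|X(s)|}\mu_n\,d\xi\qquad\text{for }|s|\les n_1,
\end{equation}
and $|X(s)|\approx t|s+y|$ for bounded $s$. In the integral (\ref{eqn - parametrix}), substitute $z=\lambda_\pm^2e^{\kappa\zeta'/\sqrt\rho}$ on the range $|\zeta'|\les\sqrt\rho$. For fixed $\zeta$ with $\Im\zeta>0$ we get
$$\ln\delta=\frac1{\pi i}\int_{1\les|\zeta'|\les\sqrt\rho}\frac{\ell\,d\zeta'}{\zeta'}+\frac1{\pi i}\int_{|\zeta'|\les\sqrt\rho}\ell\,\Big(\frac1{\zeta'-\zeta}-\frac{1_{\{|\zeta'|\g1\}}}{\zeta'}\Big)d\zeta'+\frac1{\pi i}\mc R.$$
Here $\mc R$ is an integral of $\ell\,ds$ over the two half-axes against bounded kernels, which have real limits depending only on $s+y$. By (\ref{eqn - ell limit}) and dominated convergence, the last term is $ic_\pm(y)+o(1)$, where $c_\pm$ is a real continuous function determined by $\Psi$. Likewise the middle term tends to $i\nu\ln(\kappa\zeta)$.

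In the first integral $|X(s)|\gtrsim\sqrt\rho$, so $\ell_n(X(s))=\ln|a_{X(s)}|+O(|T_n-I|(X(s)))$. By Lemma \ref{lem - gauge}(a), the error contributes $O(\sqrt\rho/t)$. Thus the first term is $-\frac i2\Theta_\pm+o(1)$, and
$$e^{-i\vartheta}\delta\to(\kappa\zeta)^{i\nu},\qquad\vartheta=\vartheta_\pm:=c_\pm(y)-\tfrac12\Theta_\pm.$$

Let $b_n$ be the limit of $(N/\cosh y)^{1/2}$. Then $\sqrt{\tau_n}\sin\alpha\to\Im\zeta/b_n$, and $p_n\to\kappa b_n^3\Re\zeta$ locally uniformly in $\xi$. In the integrals defining $A$ and $B$, the range $|\xi|>R$ contributes $O(\int_{|\xi|>R}\mu_n)$. On $|\xi|\les R$ the cutoff becomes constant, and we can integrate in $\xi$. Letting $R\to\infty$ and using (\ref{eqn - limits}), we find that $e^{-i\vartheta\sigma}P$ converges boundedly, off the real axis, to the function $P_\infty$ given by (\ref{eqn - model parametrix}) with
$$\omega_\pm(\zeta)=\sum_n\chi(-y-n)\,\eta(2-\Im\zeta/b_n)\,\eta(\pm\kappa b_n^3\Re\zeta),$$
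where $y$ takes its limiting value. Since $|e^{i\kappa\zeta^2/2}|=e^{-\kappa\Re\zeta\,\Im\zeta}$, the difference $P_\infty-P_*$ decays exponentially. So (\ref{eqn - model}) also holds for $P_\infty$.

\emph{Step 2: the limit of $E$.} We may assume that $E_\infty$ and $e^{i\vartheta}$ converge, and we use the same symbols for their limits. By (\ref{eqn - masses}) we have $\mm(\CC)\lesa\rho^{-1/2}$. Hence, in the variable $\zeta$, (\ref{eqn - energy}) bounds $E-E_\infty$ in $L^4$, and its boundary values in $L^2$, on each compact set. For large $j$ the bound is independent of the set. In particular $M=E^{-1}P$ is bounded in $L^4_{loc}(\CC)$, and $M_-$ is bounded in $L^2_{loc}(\RR)$.

The function $E_\infty MZ^{-1}$ is analytic off the real axis. Its jump $E_\infty M_-(J-J_*)Z_+^{-1}$ tends to zero in $L^2_{loc}$. So a subsequence converges weakly in $L^4_{loc}$ to an entire function $F$. By Step 1,
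$$E_\infty E^{-1}\rightharpoonup FZP_\infty^{-1}e^{-i\vartheta\sigma},$$
and this limit lies in $I+L^4(\CC)$. The function $P_\infty Z^{-1}$ is bounded and also lies in $I+L^4(\CC)$. Hence $F-e^{i\vartheta\sigma}\in L^4(\CC)$, which forces $F=e^{i\vartheta\sigma}$. Taking adjugates,
\begin{equation}\label{eqn - E limit}
EE_\infty^{-1}\rightharpoonup e^{i\vartheta\sigma}P_\infty Z^{-1}e^{-i\vartheta\sigma}=I-\frac{e^{i\vartheta\sigma}Z_1e^{-i\vartheta\sigma}}\zeta+O(|\zeta|^{-2}).
\end{equation}
Let $\eta_K=\eta(2-|\zeta|/K)$. We have $\int\eta_K\,d\nn=-\int E\,\p_{\bar\zeta}\eta_K\,\frac{d\lambda}{d\zeta}\,dA(\zeta)$, so (\ref{eqn - E limit}) gives
\begin{equation}\label{eqn - local mass}
\frac{\sqrt\rho}\pi\int\eta_K\,d\nn=-\frac{\kappa\lambda_\pm}2\,e^{i\vartheta\sigma}Z_1e^{-i\vartheta\sigma}E_\infty+O(K^{-1})+o(1).
\end{equation}
By (\ref{eqn - symmetry}) the off-diagonal entries of $\nn$ are even. So the point $-\lambda_\pm$ makes the same contribution to them.

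\emph{Step 3: the rest of the plane.} Let $S_K$ be the complement of the neighbourhoods $\{|\zeta|\les K\}$ of $\lambda_\pm$ and of their images under $\lambda\mapsto-\lambda$. We claim that
\begin{equation}\label{eqn - tight}
\lim_{K\to\infty}\limsup_{j\to\infty}\sqrt\rho\,|\nn|(S_K)=0.
\end{equation}
By (\ref{eqn - n bound}) it is enough to prove this for $\mm$, using (\ref{eqn - dbar P}) and (\ref{eqn - jump error}). The jump for $|s|>n_1$ contributes $O(1/t)$. The terms with $|n|+|\xi|>R$ contribute $\lesa\widetilde\Gamma^+/\inf_{|n|+|\xi|>R}W_n(\xi)$, which is an arbitrarily small multiple of $\rho^{-1/2}$ for large $R$. If $|n|+|\xi|\les R$, then $\sin\alpha\lesa_R\rho^{-1/2}$ on the support of $K_n$. For large $K$ and $j$, the part of this support in $S_K$ therefore has $|s+y|\g K/(2\sqrt\rho)$, and so $|p_n|\gtrsim_RK$. By (\ref{eqn - K integrals}) and (\ref{eqn - s integral}), these terms contribute $\lesa_RK^{-1}\rho^{-1/2}$. This proves (\ref{eqn - tight}).

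\emph{Step 4: the factor $e^{2i\gamma}$.} By (\ref{eqn - ell limit}) and dominated convergence, $\delta(0)=\delta_*(y)+o(1)$, where
$$\delta_*(y)=\exp\Big(\frac1{\pi i}\int_{-\infty}^{-y}\big(\ln|a(e^{s/2})|-\ln|a(ie^{s/2})|\big)\,ds\Big)$$
is computed from $\Psi$. The same is true if $x$ is replaced by any $x'\in[x,x+1]$. By (\ref{eqn - kernel}),
$$\|\Gamma^\pm(t)\|_{L^2(x,x+1)}\lesa\sum_n\min\{1,Nt^{-1/2}\}\|\mu_n\|_{L^1}\to0.$$
So we can choose $x'$ with $\Gamma^+\Gamma^-(t,x')\to0$, and Theorem \ref{thm - bounds} gives $\gamma(t,x')-\gamma(t,x)\to0$. At $x'$, (\ref{eqn - masses}) and (\ref{eqn - reconstruction}) show that $|E_0-E_\infty|\lesa(\Gamma^+\Gamma^-)^{1/2}\to0$. Consequently $e^{2i\gamma(t,x)}=\delta_*(y)+o(1)$.

We now insert (\ref{eqn - local mass}) and (\ref{eqn - tight}) into the $(2,1)$ entry of the first identity in (\ref{eqn - reconstruction}). Using (\ref{eqn - model}), we obtain
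$$\sqrt\rho\,v=\delta_*(y)\sum_\pm\pm\lambda_\pm e^{\pm i\rho-2i\vartheta_\pm}\,\overline{r(\lambda_\pm)}\,\beta_{\mp1}(|r(\lambda_\pm)|)+o(1),$$
where $r$ may be taken to be the reflection coefficient of $\Psi$. As $|\lambda_\pm|\rho^{-1/2}=(t+x)^{-1/2}$, this is the required formula, with
$$f_\pm(\tanh y)=\frac{\lambda_\pm}{|\lambda_\pm|}\,\delta_*(y)\,e^{-2ic_\pm(y)}\,\overline{r(\lambda_\pm)}\,\beta_{\mp1}(|r(\lambda_\pm)|).$$

For $u$ we use the last statement of Lemma \ref{lem - energy}. Steps 1 and 4 are unchanged, Step 2 holds with $E_0$ in place of $E_\infty$, and Step 3 holds for $|\lambda|^{-2}\nn$. In the second identity of (\ref{eqn - reconstruction}), the factor $e^{2i\gamma}$ is replaced by $\delta(0)^2e^{-2i\gamma}=\delta_*(y)+o(1)$. The factor $\pm\lambda_\pm$ is replaced by $\mp\lambda_\pm^{-1}=\lambda_\pm/|\lambda_\pm|^2$. Since $|\lambda_\pm|^{-1}\rho^{-1/2}=(t-x)^{-1/2}$, we obtain the formula for $u$ with the same $f_\pm$.
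\end{proof}

\subsection{Asymptotic Behaviour}
We now prove (\ref{eqn - asymptotics}). By (\ref{eqn - J0}) and (\ref{eqn - r bound}) we have $|f_\pm|\lesa|r(\lambda_\pm)|=o(e^{-m|y|})$ as $|y|\to\infty$. So $f_\pm$ extends continuously by zero to the endpoints.

Take $m=0$, and let $\mu$ be the sum of $\sum_nW_n\mu_n\,d\xi$ and a unit mass at the origin. Write $\mc B=\mc I\mu(x+t)$, so that $\widetilde\Gamma^++|x+t|^{-1/2}\lesa\mc B$. Suppose that for some $\epsilon>0$ and some times $t_j\to\infty$ we have $|v-v^{as}|>\epsilon\mc B$ on a set of positive measure. By Theorem \ref{thm - bounds}, for $R$ large
\begin{equation}\label{eqn - split}
|v|\les\frac\epsilon4\mc B+C_R\sup_{|n|+|\xi|\les R}G_n.
\end{equation}
The supremum is $\lesa_Rt^{-1/2}$ everywhere. It is $\lesa_R|x|^{-1}$ if $|x|\g t\tanh(R+2)$ and $t$ is large. Also $|v^{as}|\les\frac\epsilon4\mc B$ for $|x|\g ct$, if $c<1$ is close enough to one. Thus, for large $j$, the exceptional sets lie in $\{|x|\les ct_j\}$ for some $c<1$. On these sets (\ref{eqn - split}) gives $\epsilon\mc B\les\frac\epsilon4\mc B+Ct_j^{-1/2}$, and hence $\widetilde\Gamma^+\lesa\mc B\lesa t_j^{-1/2}$.

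At time $t_j$, a subsequence of the approximating solutions converges almost everywhere. So we can choose $x_j$ in the exceptional set, and an approximating solution $(u_j,v_j)$ of arbitrarily large index, with
$$|v_j-v|+|v_j^{as}-v^{as}|\les t_j^{-1}\qquad\text{at }(t_j,x_j).$$
As $\mc B\gtrsim t_j^{-1/2}$ at these points, a subsequence contradicts Lemma \ref{lem - interior}. The proof for $u$ is the same.

If $m=1$, we repeat the argument with $\mc B=t^{-1/2}$. Here $\widetilde\Gamma^\pm\lesa\mc B$ by (\ref{eqn - kernel}). The main terms are small multiples of $\mc B$ near the light cone, because $t-|x|\approx te^{-2|y|}$ and $f_\pm=o(e^{-|y|})$. This gives the remainder estimate in Theorem \ref{thm - uniform}.

Finally we examine the phase. For $\lambda$ in a compact subset of $\Omega\cap\Sigma$ the diagonal of $L$ is imaginary, and we can remove it by a unitary integrating factor. Gronwall's inequality then gives, for $\lambda$ and $\lambda'$ on the same half-axis,
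$$\big||a_\xi|-1_{\{\xi>0\}}-1_{\{\xi<0\}}|a|\big|\lesa\int_{|x|\g|\xi|}|\Psi|\,dx,\qquad|a(\lambda)-a(\lambda')|\lesa\int_\RR\min\{1,\langle x\rangle|\lambda-\lambda'|\}|\Psi|\,dx.$$
The first bound shows that, locally uniformly in $y$,
$$\Theta_\pm-|f_\pm|^2\ln\rho=\mp\frac2\pi\int_{-1}^{-\rho^{-1/2}}\ln\Big|\frac{a(\lambda_\pm e^{s/2})}{a(\lambda_\pm)}\Big|\,\frac{ds}s+O\Big(\ln\rho\int_{|x|\gtrsim\sqrt\rho}|\Psi|\,dx\Big).$$
The right hand side is $o(\ln\rho)$. If $\ln(2+|x|)\Psi\in L^1$, then the last term tends to zero. Moreover $\int_0^1\min\{1,\langle x\rangle s\}\frac{ds}s=1+\ln\langle x\rangle$, so by the second bound the integral converges locally uniformly to a continuous function of $y$. We absorb this function into the argument of $f_\pm$. The main terms are negligible near the light cone whatever the phase, so (\ref{eqn - asymptotics}) holds with the purely logarithmic phase.

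\section{Eigenvalues and Resonances}\label{sec - converse}

It remains to show that decay rules out zeros of $a$. Let $\mc U=|u|+|v|$. Both the bound (ii), by Minkowski's inequality, and the bound $\mc U\lesa t^{-1/2}$ imply that for every $s\in\RR$ and $T>0$,
\begin{equation}\label{eqn - rays}
\int_0^T\mc U(t,x-t\tanh s)^{3/2}\,dt\lesa_sT^{1/4}\qquad\text{for almost every }x.
\end{equation}
Thus the next lemma completes the proofs of Theorems \ref{thm - main} and \ref{thm - uniform}.

\begin{lemma}
If $\Psi\in L^1\cap L^2$ and (\ref{eqn - rays}) holds, then $a$ has no zeros in $\Omega$.
\end{lemma}

\begin{proof}
Suppose that $a$ vanishes at $e^{(s+i\alpha_0)/2}$. Then $\alpha_0<\pi$, since $|a|\g1$ on the imaginary axis. Let $\Lambda$ be a large integer and $\lambda=e^{(s+i\alpha)/2}$. We take $\alpha=\alpha_0$ if $\alpha_0>0$, and otherwise take $\alpha>0$ small depending on $\Lambda$. Put $b=\Im k=\cosh s\sin\alpha\approx\alpha$. The constants below are independent of $\Lambda$ and $\alpha$.

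We first show that at time zero
\begin{equation}\label{eqn - peak}
|\phi(x_0\pm\Lambda/b)|\lesa e^{-\Lambda/2}|\phi(x_0)|\qquad\text{for }x_0\in[0,1].
\end{equation}
We have $|\phi(x_0)|\approx1$ and $|\phi(x)|\lesa e^{-bx/2}$, which gives the upper sign. If $\alpha_0>0$, then $\phi$ is a multiple of $\psi$, which gives the lower sign. If $\alpha_0=0$, the Volterra equation shows that for $x<-R<0$,
$$e^{bx/2}|\phi(x)|\lesa|a(\lambda)|+e^{-b(|x|-R)}+\int_{-\infty}^{-R}\big(|\Psi|+|\Psi|^2\big)\,d\xi.$$
Choosing first $R$ large and then $\alpha$ small makes the right hand side $\lesa e^{-\Lambda}$ at $x=x_0-\Lambda/b$. This proves (\ref{eqn - peak}).

Let $T_0=\Lambda^{3/2}b^{-2}$. By (\ref{eqn - rays}) and H\"older's inequality, for almost every $x$,
\begin{equation}\label{eqn - flux}
\alpha\int_0^{T_0}\mc U(t,x-t\tanh s)\,dt\lesa\Lambda^{3/4}.
\end{equation}
Integrating (\ref{eqn - rays}) over $S=[-\Lambda/b,1+\Lambda/b]$, we also find $T\in[0,T_0]$ with
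$$\int_S\mc U(T,x-T\tanh s)^{3/2}\,dx\lesa\Lambda b^{-1}T_0^{-3/4}=\Lambda^{-1/8}b^{1/2}.$$
Hence, for every interval $S'\subset S$ of length $2/b$,
\begin{equation}\label{eqn - cells}
\int_{S'}\mc U(T,x-T\tanh s)\,dx\lesa\Lambda^{-1/12}.
\end{equation}
Approximate $\Psi$ in $L^1\cap L^2$ by data in $C_0^\infty$. The solutions converge in $C([0,T_0];L^2)$, so along a subsequence the integrals in (\ref{eqn - flux}) converge for almost every $x$. We can therefore fix $x_0$ and a smooth solution for which (\ref{eqn - peak}) and (\ref{eqn - cells}) hold, and (\ref{eqn - flux}) holds at $x=x_0$ and $x=x_0\pm\Lambda/b$. We work with this solution, and extend $\phi$ by (\ref{eqn - lax}).

We have
$$\p_t-\tanh s\,\p_x=\frac{e^{-s}(\p_t+\p_x)+e^s(\p_t-\p_x)}{2\cosh s},\qquad e^{-s}\lambda^2+e^s\lambda^{-2}=2\cos\alpha.$$
So the Hermitian part of the corresponding combination of the matrices in (\ref{eqn - lax}) is $O(\alpha\,\mc U)$. Let $h_l=|\phi(T,x_0+l/b-T\tanh s)|^2>0$. By (\ref{eqn - peak}), (\ref{eqn - flux}) and Gronwall's inequality along the three rays,
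$$h_{\pm\Lambda}\lesa e^{-\Lambda+C\Lambda^{3/4}}h_0.$$
On the other hand, at time $T$ the matrix $L$ is the sum of $-\frac b2\sigma$, an imaginary diagonal matrix, and an off-diagonal matrix of size $O(\mc U)$. So (\ref{eqn - cells}) gives
$$h_{l-1}+h_{l+1}=\big(2\cosh1+O(\Lambda^{-1/12})\big)h_l\g2h_l\qquad\text{for }|l|<\Lambda.$$
Thus $h_l$ is convex in $l$, and $h_0\les\max\{h_{-\Lambda},h_\Lambda\}$. This is a contradiction for large $\Lambda$.
\end{proof}

\begin{remark}\label{rem - sharp}
Let $1\les p,q\les\infty$. If (ii) holds for all data in $L^2$ which are small in $B^s_{p,q}$, then $B^s_{p,q}\subset B^{1/2}_{1,1}$. To see this, note first that the standing waves
$$u=\frac{e^{-it\cos\epsilon}\sin\epsilon}{\cosh(x\sin\epsilon-i\epsilon/2)},\qquad v=-\frac{e^{-it\cos\epsilon}\sin\epsilon}{\cosh(x\sin\epsilon+i\epsilon/2)}$$
violate (\ref{eqn - rays}) and have norm $O(\epsilon^{1-1/p})$. So $p=1$. If $B^s_{1,q}\not\subset B^{1/2}_{1,1}$, then this space contains the square integrable function
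$$f=\epsilon\sum_{n\g1}n^{-1}2^{n/2}\chi(2^n(x-n)).$$
Integrating the bound $|f|\les\mc I\mu$ over $|x-n|\les2^{-n}$ would give
$$\frac\epsilon n\lesa\int_\RR\min\big\{1,(2^n|\xi-n|)^{-1/2}\big\}\,d\mu(\xi).$$
This is impossible, because the sum of the right hand side over $n$ is $\lesa\mu(\RR)$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BJM} M.~Borghese, R.~Jenkins, and K.~D.~T.-R.~McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 887--920.

\bibitem{Candy} T.~Candy, \emph{Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension}, Adv. Differential Equations \textbf{16} (2011), 643--666.

\bibitem{CL} T.~Candy and H.~Lindblad, \emph{Long range scattering for the cubic Dirac equation on $\RR^{1+1}$}, Differential Integral Equations \textbf{31} (2018), 507--518, arXiv:1606.08397.

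\bibitem{Chen} X.~Chen, \emph{Failure of fixed-profile modified scattering and generalized modified scattering for the 1D defocusing cubic NLS}, arXiv:2608.02534.

\bibitem{DZ93} P.~Deift and X.~Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. (2) \textbf{137} (1993), 295--368.

\bibitem{DZ03} P.~Deift and X.~Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. \textbf{56} (2003), 1029--1077.

\bibitem{DMM} M.~Dieng, K.~D.~T.-R.~McLaughlin, and P.~D.~Miller, \emph{Dispersive asymptotics for linear and integrable equations by the $\db$ steepest descent method}, Nonlinear Dispersive Partial Differential Equations and Inverse Scattering, Fields Inst. Commun., vol.~83, Springer, 2019, arXiv:1809.01222.

\bibitem{HLQ} C.~He, J.~Liu, and C.~Qu, \emph{Massive Thirring model: inverse scattering and soliton resolution}, arXiv:2307.15323.

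\bibitem{Its} A.~R.~Its, \emph{Asymptotics of solutions of the nonlinear Schr\"odinger equation and isomonodromic deformations of systems of linear differential equations}, Soviet Math. Dokl. \textbf{24} (1981), 452--456.

\bibitem{Kamvissis} S.~Kamvissis, \emph{Long time behavior for the focusing nonlinear Schroedinger equation with real spectral singularities}, Comm. Math. Phys. \textbf{180} (1996), 325--341.

\bibitem{KM} E.~A.~Kuznetsov and A.~V.~Mikhailov, \emph{On the complete integrability of the two-dimensional classical Thirring model}, Theoret. and Math. Phys. \textbf{30} (1977), 193--200.

\bibitem{MM} K.~T.-R.~McLaughlin and P.~D.~Miller, \emph{The $\db$ steepest descent method and the asymptotic behavior of polynomials orthogonal on the unit circle with fixed and exponentially varying nonanalytic weights}, Int. Math. Res. Pap. (2006), Art. ID 48673.

\bibitem{PS} D.~E.~Pelinovsky and A.~Saalmann, \emph{Inverse scattering for the massive Thirring model}, Nonlinear Dispersive Partial Differential Equations and Inverse Scattering, Fields Inst. Commun., vol.~83, Springer, 2019, arXiv:1801.00039.

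\bibitem{Saalmann} A.~Saalmann, \emph{Long-time asymptotics for the massive Thirring model}, arXiv:1807.00623.

\bibitem{Thirring} W.~E.~Thirring, \emph{A soluble relativistic field theory}, Ann. Physics \textbf{3} (1958), 91--112.

\bibitem{Zhou} X.~Zhou, \emph{The Riemann--Hilbert problem and inverse scattering}, SIAM J. Math. Anal. \textbf{20} (1989), 966--986.

\end{thebibliography}

\end{document}
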